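\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bc}{\mathbf c}
\newcommand{\one}{\mathbf 1}
\newcommand{\T}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\ve}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\diam}{\operatorname{diam}}

\title[The boundary of the range of tree-indexed random walk]
{The boundary of the range of tree-indexed random walk in dimensions two and three}
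\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a centered random walk on $\Z^d$, $d=2$ or $3$, with finite sixth
moments, indexed by a critical Galton--Watson tree with $n$ vertices. Let
$\beta=4-2\sqrt2$ if $d=2$ and $\beta=(9-\sqrt{17})/2$ if $d=3$. We prove that
the number of boundary sites of the range, divided by $n^{\beta/4}$, converges
in distribution to a positive multiple of the total boundary local time of the
integrated super-Brownian excursion (ISE). Up to a deterministic factor, the
same limit governs the number of holes of the range and every local count
carried by its boundary. We also find the second term in the probability that a
critical branching random walk hits a distant finite set. For symmetric walks,
we obtain exact asymptotics for the probability of avoiding a finite set, and
the scaling limit of the range under this conditioning.
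\end{abstract}

\maketitle

\section{Introduction}

Attach independent displacements with law $\theta$ on $\Z^d$ to the edges of a
finite rooted tree, put the root at the origin, and place each vertex by adding
up the displacements along its ancestral line. We take for the tree a
Galton--Watson tree $\T_n$ with offspring distribution $\mu$, conditioned on
having $n$ vertices. Write $Z_n(v)$ for the position of the vertex $v$, $L_n(x)$
for the number of vertices at the site $x$, and $\cR_n=\{x:L_n(x)>0\}$ for the
range. Le Gall and Lin \cite{LGL,LGL2} showed that the critical dimension for
the size of $\cR_n$ is four. For $d\le3$, they proved that $n^{-d/4}\#\cR_n$
converges in distribution to the volume of a random compact set $\cS$, which is
a linear image of the support of ISE. In low dimensions the range is thus a
solid body. The subject of this article is its surface.

The boundary of the continuous object has been studied in detail. Prompted in
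part by an observation of Benjamini about tree-indexed walks, Mytnik and Perkins
\cite{MP}, and then Hong, Mytnik and Perkins \cite{HMP}, proved that the
boundary of the range of super-Brownian motion has dimension $\beta=d+2-p$,
where
\[
p=2\sqrt2\quad\text{if }d=2,\qquad p=\frac{1+\sqrt{17}}2\quad\text{if }d=3 .
\]
Hong \cite{Ho} constructed a natural measure $\cL$ on this boundary, called the
boundary local time. These results cannot be carried over to the lattice by an
invariance principle. Whether a site is on the boundary of $\cR_n$ may be
decided by a single vertex, while the convergence of local times in \cite{LGL}
only detects values of $L_n$ of order $n^{1-d/4}$. We show that $\cL$ is
nevertheless the scaling limit of the discrete boundary.

We work with $d\in\{2,3\}$ and under the following hypotheses:
\begin{itemize}
\item $\mu$ has mean one, variance $\rho^2>0$, and a finite exponential moment;
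\item $\theta$ is centered, has a finite sixth moment, and its support generates
the group $\Z^d$. Its covariance matrix is denoted by $M_\theta$.
\end{itemize}
Let $Q_n$ be any one of the following quantities:
\begin{itemize}
\item the number of sites of $\cR_n$ having a nearest neighbor outside $\cR_n$;
\item the number of holes of $\cR_n$, that is, of finite nearest-neighbor
components of $\Z^d\setminus\cR_n$;
\item the number of sites visited exactly $k$ times, for a fixed $k\ge1$.
\end{itemize}
Corollary~\ref{cor} states that there is a constant $c_Q\in(0,\infty)$ such that
\begin{equation}\label{intro}
n^{-\beta/4}\,Q_n\xrightarrow[n\to\infty]{\rm(d)}c_Q\,\cL(\R^d),
\end{equation}
where $\cL$ is the boundary local time of $\cS$. The limit is almost surely
positive, and the means converge too. The convergences hold jointly, so that the
ratio of any two of these quantities tends in probability to a constant.

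This is a special case of our main result, Theorem~\ref{main}. Call a real
function $F$ of a configuration $\omega:\Z^d\to\Z_+$ a \emph{boundary
functional} if it depends only on the restriction of $\omega$ to a finite set
$K$ and if, for some $c,C>0$,
\begin{equation}\label{defF}
|F(\omega)|\le C\,\Bigl(\max_K\omega\Bigr)\exp\Bigl(-c\min_K\omega\Bigr).
\end{equation}
Such a function vanishes outside the range and is negligible deep inside it.
The theorem says that, for every boundary functional, there is a constant
$\bc(F)$ such that
\[
n^{-\beta/4}\sum_{x\in\Z^d}F\bigl(L_n(x+\cdot)\bigr)\,\delta_{n^{-1/4}x}
\xrightarrow[n\to\infty]{\rm(d)}\bc(F)\,\cL ,
\]
jointly with the convergence of the walk to the Brownian snake.

The constants are related to a form of capacity. Set
$|z|=(z\cdot M_\theta^{-1}z)^{1/2}$. By Theorem~\ref{hitting}, a branching
random walk started from one particle at $z$ hits a finite nonempty set $K$ with
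probability
\[
\frac{2(4-d)}{\rho^2|z|^2}+\frac{\mathrm b(K)+o(1)}{|z|^p},\qquad z\to\infty .
\]
The first term is due to Le Gall and Lin \cite{LGL} (see also Chen and Lin
\cite{CL}) and does not depend on $K$. The coefficient $\mathrm b(K)$ is a
low-dimensional counterpart of the branching capacity introduced by Zhu
\cite{Zhu} for $d\ge5$.

Finally, when $\theta$ is symmetric, Theorem~\ref{avoid} shows that the
probability for $\cR_n$ to avoid a finite set, which does not cut the origin off
from infinity, is equivalent to a constant times $n^{\beta/4-1}$. Under this
conditioning, the range converges to $\cS$ seen from a typical point of its
boundary. This is an analog of the one-dimensional results of Le Gall
\cite{LG06} and Le Gall and Weill \cite{LGW}, from which we borrow the idea of
rerooting. The avoidance exponent was found for the Brownian snake by Abraham
and Werner \cite{AW}. For branching random walk, the probability of avoiding a
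point is the subject of a recent preprint of Le Gall \cite{LG26}. Its full text
was not available to us, and we claim no priority for estimates of this
probability, or of the closely related mean number of boundary sites.

Our proofs compare a microscopic count, in $L^2$, with a count on an
intermediate scale which the scaling limit can detect. This strategy was used by
Garban, Pete and Schramm \cite{GPS} for pivotal points in percolation. It
requires exact asymptotics for one-point and two-point functions. Their
continuous versions were studied in \cite{MP,Ho} by means of Bessel processes.
On the lattice we use instead barriers, compactness and uniqueness for the
limiting equations. The estimates concern unconditioned trees, and we transfer
them to $\T_n$ by a randomized version of the centroid decomposition of Aldous
\cite{Al}. Our hypothesis on $\mu$ is that of \cite{LGL}, but our moment
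hypothesis on $\theta$ is stronger.

Section~\ref{sec2} collects preliminaries, and Section~\ref{sec3} contains the
one-point and two-point estimates. The results for $\T_n$ are proved in
Section~\ref{sec4}, and their analog for branching random walk in
Section~\ref{sec5}. We end with some questions in Section~\ref{sec6}.

\section{Preliminaries on trees and the Brownian snake}\label{sec2}

\subsection{Random walk estimates}

We always use the norm $|z|=(z\cdot M_\theta^{-1}z)^{1/2}$. We set
$\br z=1\vee|z|$ and $\Delta=\sum_{i,j}(M_\theta)_{ij}\partial_i\partial_j$, so
that $\Delta|z|^{-a}=a(a+2-d)|z|^{-a-2}$. Put
\[
A=\frac{2(4-d)}{\rho^2},\qquad q=p+2-d=4-\beta .
\]
Then $pq=2\rho^2A$, and therefore
\begin{equation}\label{symbol}
\Bigl(\rho^2A|z|^{-2}-\tfrac12\Delta\Bigr)|z|^{-a}=\tfrac12(p-a)(q+a)\,|z|^{-a-2}.
\end{equation}
We will use the inequalities $2.5<p<2.9$ and $9/8<\beta<5/2$. The letters $c,C$
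denote positive constants whose values may change.

Let $Pf(z)=\sum_y\theta(y)f(z+y)$. Since $\theta$ is centered and generates
$\Z^d$, the corresponding random walk is irreducible. Let $0\le a\le3$ and
$z\in\Z^d\setminus\{0\}$. Suppose that $|\psi|\le C$ on $\Z^d$ and that, on the
open ball of radius $|z|/2$ around $z$, $\psi$ is smooth and its derivatives of
order $k\le3$ are bounded by $C|z|^{-a-k}$. Jumps of length at least $|z|/2$
contribute $O(|z|^{k-6})$ to the $k$th absolute moment of $\theta$, so Taylor's
formula gives
\begin{equation}\label{taylor}
P\psi(z)=\psi(z)+\tfrac12\Delta\psi(z)+O(|z|^{-a-3}).
\end{equation}
In particular $P\br\cdot^{-a}\le C\br\cdot^{-a}$.

\begin{lemma}\label{comp}
Let $\Omega\subset\Z^d$, and suppose that $0\le m(z)\le1-c\br z^{-2}$ on
$\Omega$ for some $c\in(0,1)$. If $f$ is bounded, $f\le mPf$ on $\Omega$ and
$f\le0$ outside $\Omega$, then $f\le0$.
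\end{lemma}

\begin{proof}
We have $f^+\le(1-c\br\cdot^{-2})Pf^+$ everywhere. Hence
$f^+(z)\le\|f\|_\infty\,\EE\prod_{k\geq0}(1-c\br{S_k}^{-2})$, where $S$ is the
random walk started at $z$. The product vanishes a.s., by the law of the
iterated logarithm.
\end{proof}

\begin{lemma}\label{compact}
Let $\Omega\subset\R^d$ be open, and let $N\to\infty$ along a sequence. Let
$f_N:\Z^d\to\R$ satisfy $\|f_N\|_\infty=O(N^3)$. Suppose that
$f_N(\lfloor N\cdot\rfloor)$ and $N^2(Pf_N-f_N)(\lfloor N\cdot\rfloor)$ are
uniformly bounded, for large $N$, on each compact subset of $\Omega$. Then,
along a subsequence, the first function converges locally uniformly to a
continuous function $f$, and the second converges to $\frac12\Delta f$ in the
sense of distributions on $\Omega$.
\end{lemma}

\begin{proof}
The statement is local. If we set $f_N=0$ outside $NH$, where $H\subset\Omega$
is a closed ball, then $N^2(Pf_N-f_N)$ changes by $O(N^{2+3-6})$ at distance at
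least $cN$ from the complement of $NH$. So we may assume that $f_N$ is uniformly
bounded.

Let $S$ be the continuous-time walk with generator $P-I$, started at a point $z$
such that $z/N$ lies in a given compact subset of $\Omega$. Stopping $S$ when it
leaves a ball of radius $cN$ and using Doob's inequality, we get
$|f_N(z)-\EE f_N(S_t)|\le Ct/N^2$. The laws of $S_t$ for two starting points
$z,z'$ are at total variation distance at most $C|z-z'|t^{-1/2}$. Indeed, when
$\theta(z'-z)>0$ this follows from the same fact for a Poisson variable, and the
support of $\theta$ generates $\Z^d$. Taking $t=\eta N^2$ gives
\[
|f_N(z)-f_N(z')|\le C\eta+C\eta^{-1/2}|z-z'|/N ,
\]
and the Arzel\`a--Ascoli argument applies. The last assertion follows by
summation by parts against a smooth test function.
\end{proof}

\subsection{Tree-indexed random walk}

Under $\bP_z$, we consider an unconditioned Galton--Watson tree $\T$ and the
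random walk $Z$ indexed by $\T$ with its root at $z$. We write $L(x)$ for the
number of vertices at $x$ and $\diam$ for the diameter of the range. We reserve
$\PP$ and $\EE$ for the other models. When dealing with $\T_n$, we only consider
those $n\ge4$ for which $\pi(n):=\bP_0(\#\T=n)>0$, and we set $N=n^{1/4}$.

Kemperman's formula and the local limit theorem give, for such $n$ and all
$j,k\ge0$,
\begin{equation}\label{kemp}
\pi(n)\ge cn^{-3/2},\qquad \pi^{*k}(j)\le C(k+1)(j+1)^{-3/2},\qquad
\lim_{l\to\infty}\sqrt l\,\bP_0(\#\T\ge l)=\frac2{\rho\sqrt{2\pi}} .
\end{equation}
We also need two estimates from \cite{LGL}:
\begin{equation}\label{arm}
\lim_{z\to\infty}|z|^2\,\bP_z(L(0)>0)=A,\qquad \bP_0(\max|Z|\ge R)\le CR^{-2}.
\end{equation}
The first is Theorem~7 there. The second holds because, by Proposition~6 there,
the maximal displacement of $j$ independent trees, divided by $\sqrt j$, is
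tight.

Set $\Phi(s)=1-\sum_k\mu(k)(1-s)^k$ for $s\in[0,1]$. This function is smooth,
increasing and concave, with $\Phi(s)=s-\rho^2s^2/2+O(s^3)$ and
$|\Phi''|\le\rho^2$.

We now describe how $\T_n$ will be cut. Let $\eta\in(0,1/4]$, and let $\tau$ be
an independent variable, uniform on $[(1-2\eta)n,(1-\eta)n]$. We count a vertex
among its own descendants. Since $\tau\ge n/2$, the vertices with more than
$\tau$ descendants form a path starting at the root. Let $v_*$ be the last of
them and $k_*$ its number of children. Let $\T^0$ be obtained by removing the
strict descendants of $v_*$, and let $\T^1,\dots,\T^{k_*}$ be the subtrees
rooted at the children of $v_*$. These \emph{pieces}, which keep their spatial
positions, partition the vertices of $\T_n$.

\begin{lemma}\label{cut}
For every nonnegative function $G$ of a spatial tree which is invariant under
translations,
\[
\EE\Bigl[(k_*+1)\sum_{i=0}^{k_*}G(\T^i)\Bigr]\le C\eta^{-1}N^2\,\bE_0[G\,;\,\#\T\le n].
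\]
\end{lemma}

\begin{proof}
Set $G_l=\bE_0[G;\#\T=l]$. A tree with a marked vertex having $k$ children is
specified by $k+1$ pieces, of sizes $n_0,\dots,n_k$, and by a leaf of the first
piece. Its Galton--Watson probability is $\mu(k)/\mu(0)$ times the product of
those of the pieces. The marked vertex is $v_*$ if and only if
$\max_{i\ge1}n_i\le\tau<n_1+\dots+n_k+1$. For any $i\ge1$, this has probability
at most $(j+1)/(\eta n)$, where $j=n-n_0-n_i$.

By \eqref{kemp}, the terms with $i\ge1$ thus contribute at most
\[
Cn^{3/2}\sum_{k\ge1}k^2\mu(k)\sum_{l\le n}G_l\sum_{n_0+j=n-l}
n_0\pi(n_0)\,\pi^{*(k-1)}(j)\,\frac{j+1}{\eta n}
\le\frac{C\sqrt n}\eta\sum_{l\le n}G_l ,
\]
because the sum of $n_0^{-1/2}(j+1)^{-1/2}$ over $n_0+j=n-l$ is bounded.

For the term $i=0$, we define $j$ using the largest of the $k$ subtrees. Since
$n_1+\dots+n_k>n/2-1$, this subtree has size $l'\ge n/(4k)$, and
$\pi(l')\le C(k/n)^{3/2}$. The contribution is at most
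\[
Cn^{3/2}\sum_{k\ge1}k^2\mu(k)\sum_{l\le n}l\,G_l\,\Bigl(\frac kn\Bigr)^{3/2}
\sum_{j\le n}\pi^{*(k-1)}(j)\,\frac{j+1}{\eta n}
\le\frac{C\sqrt n}\eta\sum_{l\le n}G_l .\qedhere
\]
\end{proof}

\begin{lemma}\label{diam}
For $N,R\ge1$, we have $\bP_0(\diam\ge R,\ \#\T\le N^4)\le CNR^{-3}$.
Consequently, $\PP(\diam\cR_n\ge tn^{1/4})\le Ct^{-3}$ for $t\ge1$.
\end{lemma}

\begin{proof}
Let $l(z)$ be a coordinate of $z$ or its opposite, and set
$f(z)=\bE_z[e^{-\#\T/N^4};\min l(Z)\le0]$. By \eqref{kemp},
$s:=\bE_0[1-e^{-\#\T/N^4}]\ge cN^{-2}$. If $l(z)>0$, a union bound over the
children of the root gives $f(z)\le\Phi'(s)Pf(z)\le(1-cN^{-2})Pf(z)$. By the
one-dimensional version of \eqref{taylor}, $\psi=(1\vee l)^{-3}$ satisfies
$\psi\ge(1-cN^{-2})P\psi$ on $\{l\ge C'N\}$ if $C'$ is large. Elsewhere
$f\le CN\psi$ by \eqref{arm}. Lemma~\ref{comp} gives $f\le CN\psi$ everywhere,
and the first bound follows.

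If $\diam\cR_n\ge tn^{1/4}$, then some piece has diameter at least
$tn^{1/4}/6$, or some edge carries a displacement of at least this length. We
bound the first event by Lemma~\ref{cut} with $\eta=1/4$. The second has
probability at most $Ct^{-4}$.
\end{proof}

\subsection{The Brownian snake and its boundary local time}

We use the normalization of \cite[Section~2.3]{LGL}. The excursion measure of
the Brownian snake is $\N_0=\int_0^\infty(8\pi s^3)^{-1/2}\,\N_0^{(s)}\,ds$,
where $\N_0^{(s)}$ is the law of the snake with duration $s$. Let $\widehat W$
be the tip of the snake and $V=\sqrt{2/\rho}\,M_\theta^{1/2}\widehat W$. We
write $\cS$ for the range of $V$, $\cI$ for its occupation measure, and
$(\ell^x)$ for the continuous density of $\cI$. We have $\N_0(\ell^x>0)>0$ for
$x\ne0$ (see \cite[Propositions~1 and~2]{LGL}).

Let $v_0,\dots,v_{n-1}$ be the vertices of $\T_n$ in lexicographical order. By
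the theorem of Janson and Marckert \cite{JM}, in the form \cite[(18)]{LGL}, we
can construct all the spatial trees $(\T_n,Z_n)$ and a snake with law
$\N_0^{(1)}$ on one probability space, in such a way that
\begin{equation}\label{snake}
\sup_{0\le s<1}\bigl|N^{-1}Z_n(v_{\lfloor ns\rfloor})-V_s\bigr|\longrightarrow0\quad\text{a.s.}
\end{equation}
On this space, by \cite[Theorem~4 and formula~(20)]{LGL},
\begin{equation}\label{LT}
N^{d-4}L_n(x_n)\longrightarrow\ell^x\quad\text{in probability, whenever }x_n/N\to x\ne0 .
\end{equation}

\begin{lemma}\label{scaling}
Let $G$ be bounded and continuous on $\R_+^k$, with $G(0)=0$. If $N\to\infty$
and $x_N^i/N\to x^i\ne0$ for $1\le i\le k$, then
\[
N^2\,\bE_0\bigl[G\bigl((N^{d-4}L(x_N^i))_{i\le k}\bigr)\bigr]\longrightarrow
\frac2\rho\,\N_0\bigl[G\bigl((\ell^{x^i})_{i\le k}\bigr)\bigr].
\]
\end{lemma}

\begin{proof}
By \eqref{kemp}, the measure $N^2\bP_0(\#\T/N^4\in ds)$ converges weakly on
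$[\eta,1/\eta]$ to $\frac2\rho(8\pi s^3)^{-1/2}ds$. Together with \eqref{LT} and
scaling, this proves the claim with $\#\T/N^4$ and the duration restricted to
$[\eta,1/\eta]$. Larger trees contribute $O(\eta^{1/2})$ by \eqref{kemp}, and
smaller trees contribute $O(\eta^{1/4})$ by Lemma~\ref{diam}.
\end{proof}

For $t>0$, define
\begin{equation}\label{Lt}
\cL^t(dx)=t^{-q}\,\ell^x\exp(-t^{d-4}\ell^x)\,dx .
\end{equation}
Hong \cite[Theorem~1.3, Corollary~1.7 and its proof]{Ho} proved the following,
with the parameter $\lambda=t^{d-4}$ and up to constant factors and a linear
change of variables. As $t\to0$, $\cL^t$ converges weakly to a finite measure
$\cL$, in measure on every event of finite $\N_0$-measure. The support of $\cL$
is $\partial\cS$, and it does not contain $0$. The same holds, with convergence
in probability, when $\ell$ and $\cS$ are the total local time and the range of
a super-Brownian motion started from a point mass at $0$.

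\begin{proposition}\label{hong}
Under $\N_0^{(1)}$, $\cL^t$ converges weakly in probability, as $t\to0$, to a
finite measure $\cL$ with support $\partial\cS$. Moreover $\cL(\R^d)>0$ and
$\cL(\{0\})=0$ a.s.
\end{proposition}

\begin{proof}
Fix $a>1$, condition $\N_0$ on the duration lying in $[1,a^4]$, and rescale the
snake to have duration one. Hong's theorem then shows that, under $\N_0^{(1)}$
and for a certain independent variable $\xi\in[1,a]$, the measures
$\cL^{t/\xi}$ converge in probability to a finite measure with support
$\partial\cS\not\ni0$. Since $t^q\cL^t$ increases with $t$,
\[
a^{-q}\cL^{t/\xi}\le\cL^t\le a^q\cL^{at/\xi}.
\]
As $a$ is arbitrarily close to $1$, $\cL^t(\varphi)$ is Cauchy in probability
for every continuous $\varphi\ge0$. All these measures live on the compact set
$\cS$, so they converge. The same inequalities identify the support of the
limit.
\end{proof}

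\section{One-point and two-point estimates}\label{sec3}

We first study boundary functionals of a product form. A \emph{probe} is a
triple $(r,g,\Lambda)$ of one of two kinds:
\begin{itemize}
\item \emph{Microscopic}: $r=1$, and $g:\Z^d\to[0,\infty]$ is nonzero with
finite support. The variable $\Lambda_x$ is either $L(x)$ or, for some fixed
$e\in\Z^d$, the number of leaves at $x$ whose parent is at $x-e$.
\item \emph{Mesoscopic}: $r\ge1$, $g=r^{d-4}\one_{\{0\}}$ and $\Lambda_x=L(x)$.
\end{itemize}
Counts of leaves are only needed for Theorem~\ref{avoid}. Since
$\Lambda_x\le L(x)$, we may take $\Lambda=L$ when proving upper bounds. With the
convention $\infty\cdot0=0$, set
\[
X_x=\exp\Bigl(-\sum_ag(a)L(x+a)\Bigr),\qquad Y_x=r^{-q}\Lambda_xX_x .
\]
We refer to a probe by the letter $Y$, and write $Y^{(r)}$ in the mesoscopic
case. Note that $Y^{(r)}_x\le r^{2-p}(1-X_x)$. \emph{Constants may depend on the
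microscopic probes under consideration, but never on $r$.}

Let $u(z)=\bE_z[1-X_0]$, $w(z)=\bE_z[Y_0]$ and $m=e^{-g}\Phi'(Pu)$. Decomposing
the tree at its root gives
\begin{equation}\label{eqs}
u=1-e^{-g}+e^{-g}\Phi(Pu),\qquad w=mPw+r^{-q}(1-u)\one_{\{0\}} .
\end{equation}
The second equation is for $\Lambda=L$. For counts of leaves, $w=mPw$ still
holds outside a finite set.

\begin{lemma}\label{ulem}
There exists $\delta\in(0,1/10]$ such that, for every $z\in\Z^d$,
\[
c(r+|z|)^{-2}\le u(z)\le C\br z^{-2},\qquad
\bigl|u(z)-A\br z^{-2}\bigr|\le Cr^\delta\br z^{-2-\delta}.
\]
Consequently, for some constant $C_0$,
\begin{equation}\label{H}
\bigl|1-m(z)-\rho^2A|z|^{-2}\bigr|\le C_0\,r^\delta|z|^{-2-\delta},\qquad z\ne0 .
\end{equation}
\end{lemma}

\begin{proof}
The upper bound on $u$ follows from \eqref{arm}. Choose $a$ with $g(a)>0$. If
$R_0$ is large and $|z|\ge R_0r$, then $g(a)\ge|z|^{d-4}$, so that
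\[
u(z)\ge\bE_z\bigl[1-\exp(-|z|^{d-4}L(a))\bigr]\ge c|z|^{-2}
\]
by Lemma~\ref{scaling} and compactness of the unit sphere. Next,
$u\ge\Phi(Pu)$ implies that $f=u\wedge r^{-2}$ satisfies
$f\ge\Phi(Pf)\ge e^{-C/r^2}Pf$. For suitable constants $C',C''$, a random walk
started in $\{|z|\le R_0r\}$ lies in $\{R_0r\le|z|\le C''r\}$ at time
$\lceil C'r^2\rceil$ with probability at least $1/2$. Iterating the inequality
for $f$, we get $u\ge cr^{-2}$ on $\{|z|\le R_0r\}$.

Let $u_0=A\br\cdot^{-2}$. Since $\Delta u_0=\rho^2u_0^2$ outside the unit ball,
\eqref{taylor} gives $\Phi(Pu_0)=u_0+O(|z|^{-5})$ for large $|z|$. For such $z$,
\begin{equation}\label{diff}
u-u_0=\widehat m\,P(u-u_0)+O(|z|^{-5}),\qquad
\widehat m=1-\frac{\rho^2}2(Pu+Pu_0)+O(|z|^{-4}),
\end{equation}
where $\widehat m$ is the mean of $\Phi'$ between $Pu$ and $Pu_0$. The lower
bound on $u$ shows that $1-\widehat m\ge(4-d+c)|z|^{-2}$ for $|z|\ge R_1r$, if
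$R_1$ is large. On the other hand, $\frac12a(a+2-d)$ equals $4-d$ at $a=2$. By
\eqref{taylor}, we can therefore choose $\delta$ small and $R_1$ large so that
$\psi=\br\cdot^{-2-\delta}$ satisfies
$\psi-\widehat mP\psi\ge c|z|^{-4-\delta}$ for $|z|\ge R_1r$. For $|z|<R_1r$ we
have $|u-u_0|\le C\br z^{-2}\le Cr^\delta\psi$. Lemma~\ref{comp} extends this
bound to $\Z^d$. Finally \eqref{H} follows from
$\Phi'(s)=1-\rho^2s+O(s^2)$.
\end{proof}

The next lemma is the source of the exponent $p$. For $R\ge1$, set
\[
\psi_R^+(z)=\br z^{-p}\bigl(2-(1\wedge (R/|z|))^\delta\bigr),\qquad
\psi_R^-(z)=|z|^{-p}\bigl(1+(R/|z|)^\delta\bigr)\one_{\{|z|\ge R\}} .
\]

\begin{lemma}\label{linear}
Let $r\ge1$ and $\delta\in(0,1/10]$, and let $m:\Z^d\to[0,1]$ be any function
satisfying \eqref{H}. There are constants $\Gamma\ge1$, $c$, $C$ and a function
$\epsilon(t)$ tending to $0$ as $t\to\infty$, which depend on $m$ and $r$ only
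through $C_0$ and $\delta$, such that the following hold.
\begin{enumerate}
\item[(i)] If $R\ge\Gamma r$ and $|z|\ge2R$, then
$\pm(\psi_R^\pm-mP\psi_R^\pm)(z)\ge cR^\delta|z|^{-p-2-\delta}$.
\item[(ii)] Suppose that $|f(z)|\le C_0(r\wedge\br z)^{-p}$ for all $z$, and that
$|f-mPf|(z)\le C_0r^\delta|z|^{-p-2-\delta}$ for $z\ne0$. Then
$|f|\le C\br\cdot^{-p}$, and there is a number $\kappa$ such that
$\bigl||z|^pf(z)-\kappa\bigr|\le\epsilon(|z|/r)$ for all $z$.
\item[(iii)] If $R\ge\Gamma r$, $f\ge0$ is bounded and $f\ge mPf$ on
$\{|z|\ge2R\}$, then
\[
\liminf_{z\to\infty}|z|^pf(z)\ge\tfrac12\min_{R\le|z|\le2R}|z|^pf(z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $\psi$ as in \eqref{taylor}, the hypothesis \eqref{H} gives
\begin{equation}\label{op}
(\psi-mP\psi)(z)=\rho^2A|z|^{-2}\psi(z)-\tfrac12\Delta\psi(z)+O(r^\delta|z|^{-a-2-\delta}).
\end{equation}
Apply this to $\psi_R^\pm$ with $a=p$. By \eqref{symbol}, the main term is
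$\pm\frac12\delta(p+q+\delta)R^\delta|z|^{-p-2-\delta}$, which dominates the
error when $R/r$ is large. This proves (i). We also take $\Gamma$ so large that
$1-m\ge c|z|^{-2}$ for $|z|\ge\Gamma r$, which allows us to use
Lemma~\ref{comp}. Then (iii) follows by comparing $f$ with a multiple of
$\psi_R^-$, and the first claim of (ii) by comparing $\pm f$ with
$C\psi^+_{\Gamma r}$.

Let $\epsilon_0(t)$ be the supremum of the oscillation of $|z|^pf(z)$ on
$\{R\le|z|\le2R\}$, over all $r,m,f$ as in (ii) and all $R\ge tr$. We claim that
$\epsilon_0(t)\to0$. Take a sequence of such data with $R/r\to\infty$.
Lemma~\ref{compact} applies to $R^pf$ with $N=R$, and every subsequential limit
$f_\infty$ satisfies
\[
\tfrac12\Delta f_\infty=\rho^2A|z|^{-2}f_\infty,\qquad|f_\infty|\le C|z|^{-p}
\qquad\text{on }\R^d\setminus\{0\}.
\]
After a linear change of variables, $\Delta$ is the usual Laplacian. The
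coefficient of $f_\infty$ on a spherical harmonic of degree $j$ is then a
combination of the two powers $|z|^{-a}$ with $a(a+2-d)=pq+j(j+d-2)$. The bound,
which holds both near $0$ and near infinity, leaves only $a=p$ and $j=0$. Hence
$|z|^pf_\infty$ is constant, proving the claim.

Now let $R=tr$ with $t\ge\Gamma$, let $\kappa_R$ be a value of $|z|^pf(z)$ on
$\{R\le|z|\le2R\}$, and set $\widetilde f=(f-\kappa_R|z|^{-p})\one_{\{|z|\ge R\}}$.
Applying \eqref{op} to $f-\widetilde f$, we get
$|\widetilde f-mP\widetilde f|\le Cr^\delta|z|^{-p-2-\delta}$ for $|z|\ge2R$.
Elsewhere $|\widetilde f|\le\epsilon_0(t)\psi_R^+$. By (i) and Lemma~\ref{comp},
$|\widetilde f|\le C(\epsilon_0(t)+t^{-\delta})\psi_R^+$ on $\Z^d$. Thus
$|z|^pf(z)$ satisfies the Cauchy criterion with the required uniformity.
\end{proof}

\begin{theorem}\label{hitting}
For every finite nonempty $K\subset\Z^d$, there is a real number $\mathrm b(K)$
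such that
\[
\bP_z(Z\text{ visits }K)=A|z|^{-2}+\mathrm b(K)\,|z|^{-p}+o(|z|^{-p}),\qquad z\to\infty .
\]
\end{theorem}

\begin{remark}
Like the hitting probability, $\mathrm b$ is nondecreasing and satisfies
$\mathrm b(K\cup K')+\mathrm b(K\cap K')\le\mathrm b(K)+\mathrm b(K')$ when
$K\cap K'\ne\emptyset$. It is translation invariant because $p<3$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{hitting}]
Take $g=\infty\cdot\one_K$, so that $u$ is the hitting probability. Extend the
function $\widehat m$ of \eqref{diff} by $0$ to the finitely many remaining
sites. By Lemma~\ref{ulem}, it satisfies \eqref{H} with $r=1$. Since
$p+2+\delta\le5$, Lemma~\ref{linear}(ii) applies to $u-u_0$.
\end{proof}

\begin{proposition}\label{onepoint}
For every probe, $w\le C\br\cdot^{-p}$, and there is a number $\kappa(Y)$ such
that $\bigl||z|^pw(z)-\kappa(Y)\bigr|\le\epsilon(|z|/r)$, with $\epsilon$ as in
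Lemma~\ref{linear}. As $r\to\infty$, $\kappa(Y^{(r)})$ converges to a limit
$\kappa_*\in(0,\infty)$.
\end{proposition}

\begin{proof}
For a mesoscopic probe, $w\le r^{2-p}u\le C(r\wedge\br\cdot)^{-p}$. For a
microscopic probe, sorting the vertices counted by $L(0)$ according to their
generation gives $w\le\sum_k(mP)^k\one_{\{0\}}\le(1-m(0))^{-1}$, and $m(0)<1$
because $u>0$. In both cases Lemma~\ref{linear}(ii) applies.

By Lemma~\ref{scaling}, if $r\to\infty$ and $z_r/r\to x\ne0$, then
\[
r^p\,\bE_{z_r}[Y_0^{(r)}]\longrightarrow\frac2\rho\,\N_0\bigl[\ell^{-x}\exp(-\ell^{-x})\bigr]>0 .
\]
Taking $|x|$ large and using the first assertion, we see that
$\kappa(Y^{(r)})$ satisfies the Cauchy criterion. Its limit is positive by the
last display and Lemma~\ref{linear}(iii) with $R=\Gamma r$.
\end{proof}

We turn to two probes $Y$ and $Y'$, placed at sites $x$ and $y$. Primes refer to
the second probe, and a subscript on a function denotes a translation, as in
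$u_x=u(\cdot-x)$. Set
\[
\bar u(z)=\bE_z[1-X_xX'_y],\quad w_1(z)=\bE_z[Y_xX'_y],\quad
w_2(z)=\bE_z[X_xY'_y],\quad w_{12}(z)=\bE_z[Y_xY'_y],
\]
and $\bar m=e^{-g_x-g'_y}\Phi'(P\bar u)$. Then
$u_x\vee u'_y\le\bar u\le u_x+u'_y$ and $\bar m\le m_x\wedge m'_y$. Except
within a bounded distance of $x$ and $y$, the decomposition at the root gives
\begin{equation}\label{eqs2}
\bar u=\Phi(P\bar u),\qquad w_i=\bar mPw_i,\qquad
w_{12}=\bar mPw_{12}-\Phi''(P\bar u)\,Pw_1\,Pw_2 .
\end{equation}

\begin{lemma}\label{twobound}
Let $D=\br{x-y}$ and $\chi_r(z)=(r+|z|)^2\br z^{-p}$. For all $x,y,z\in\Z^d$,
\begin{align}
\bE_z[Y_xY'_y]&\le CD^{-p}\bigl(\chi_r(z-x)+\chi_{r'}(z-y)\bigr),\label{b1}\\
\bE_z[Y_xY'_y]&\le CD^{2-p}\bigl(\br{z-x}^{-p}+\br{z-y}^{-p}\bigr),\label{b2}\\
\bE_z[Y_x(1-X'_y)]&\le CD^{-2}\chi_r(z-x).\label{b3}
\end{align}
\end{lemma}

\begin{proof}
We may take $\Lambda=\Lambda'=L$. Let $\sigma=Pw+r^{-q}\one_{\{0\}}$ and
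$\psi(z)=(r^2+|z|^2)^{1-p/2}$. We first show that, for suitable constants, the
function $\Psi=C_1\psi+C_2r^{4-p}u$ satisfies
\begin{equation}\label{super}
\Psi\ge mP\Psi+\sigma\quad\text{and}\quad\Psi\le C\chi_r\qquad\text{on }\Z^d .
\end{equation}
The second bound follows from $u\le C\br\cdot^{-2}$. By \eqref{op} and
\eqref{symbol} with $a=p-2$, we have $\psi-mP\psi\ge c|z|^{-p}\ge c'\sigma$ for
$|z|\ge R_2r$, if $R_2$ is large. Everywhere, $\psi-mP\psi\ge\psi-P\psi\ge-Cr^{-p}$,
since the second derivatives of $\psi$ are $O(r^{-p})$. Next,
$\Phi(s)-s\Phi'(s)\ge cs^2$ on $[0,1]$, so \eqref{eqs} gives
\[
u-mPu\ge c\bigl((Pu)^2+1-e^{-g}\bigr).
\]
For both kinds of probes $w\le Cr^{2-p}u$, and $Pu\ge cr^{-2}$ on
$\{|z|\le R_2r\}$. On this ball, it follows that
$r^{4-p}(u-mPu)\ge c(\sigma+r^{-p})$. For the term $r^{-q}\one_{\{0\}}$ of
$\sigma$, we used $r^{4-p}(1-e^{-g(0)})\ge cr^{2-q}$ in the mesoscopic case, and
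$Pu(0)>0$ in the microscopic case. Choosing $C_1$ and then $C_2$ large proves
\eqref{super}.

The function $w_{12}$ is a sum over pairs of vertices located at $x$ and $y$.
Either they descend from the same child of the root, or they descend from
different children, or one of them is the root. Hence
\begin{align}
w_{12}&\le\bar mPw_{12}+\rho^2Pw_x\,Pw'_y+r^{-q}w'_y\one_{\{x\}}+(r')^{-q}w_x\one_{\{y\}}\label{rec}\\
&\le\bar mPw_{12}+CD^{-p}(\sigma_x+\sigma'_y),\notag
\end{align}
because $\br{z-x}\vee\br{z-y}\ge D/2$ for every $z$. The same inequality holds if
the pair is restricted to the first $k$ generations on the left and to the first
$k-1$ generations on the right. Induction on $k$ and \eqref{super} give
$w_{12}\le CD^{-p}(\Psi_x+\Psi'_y)$, which proves \eqref{b1}.

If $D<r$, then $Y$ is mesoscopic and $Y_x\le r^{2-p}\le D^{2-p}$, so \eqref{b2}
follows from Proposition~\ref{onepoint}. The case $D<r'$ is symmetric. Otherwise
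let $R=\Gamma D$. For $|z-x|\le3R$, \eqref{b2} follows from \eqref{b1}. For
$|z-x|>3R$, \eqref{rec} gives
\[
w_{12}-\bar mPw_{12}\le C|z-x|^{-2p}\le CD^{2-p}R^\delta|z-x|^{-p-2-\delta},
\]
since $\delta\le p-2$. We obtain \eqref{b2} by comparing $w_{12}$ with
$CD^{2-p}(\psi_R^+(\cdot-x)+\psi_R^+(\cdot-y))$, using
Lemmas~\ref{comp} and~\ref{linear}(i).

Finally, \eqref{b3} follows from Proposition~\ref{onepoint} if $D/r$ is bounded.
So we assume that $D/r$ is large, and set $f=w_x-w_1$. On $\{|z-x|\le D/2\}$, we
have $g'_y=0$ and $m_x-\bar m\le\rho^2Pu'_y\le CD^{-2}$. Subtracting the second
equation of \eqref{eqs} and its analog for $w_1$, we get on this ball
\[
f=m_xPf+(m_x-\bar m)Pw_1+r^{-q}(\bar u-u_x)\one_{\{x\}}\le m_xPf+CD^{-2}\sigma_x .
\]
Outside the ball, $f\le w_x\le CD^{-2}\Psi_x$. Lemma~\ref{comp} and
\eqref{super} give $f\le CD^{-2}\Psi_x$ everywhere.
\end{proof}

The following proposition is the key step. It shows that, seen from a distance,
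a probe is described by the single number $\kappa$. Call a sequence $(r_N)$
\emph{intermediate} if $r_N\to\infty$ and $r_N/N\to0$.

\begin{proposition}\label{twolimit}
Let $x,y$ be distinct points of $\R^d\setminus\{0\}$. There are numbers
$U,U_1,U_2,U_{12}$, depending on $x,y$ but not on the probes, with the following
property. Let each of $Y,Y'$ be either a fixed microscopic probe or $Y^{(r_N)}$,
where $(r_N)$ is intermediate. Set $\kappa=\kappa(Y)$ in the first case and
$\kappa=\kappa_*$ in the second, and define $\kappa'$ likewise. If the probes
are placed at $x_N,y_N$, where $x_N/N\to x$ and $y_N/N\to y$, then
\[
\bigl(N^2\bar u,\ N^pw_1,\ N^pw_2,\ N^{2p-2}w_{12}\bigr)(0)\longrightarrow
\bigl(U,\ \kappa U_1,\ \kappa'U_2,\ \kappa\kappa'U_{12}\bigr).
\]
\end{proposition}

\begin{proof}
By \eqref{eqs2}, \eqref{b2} and the one-point bounds, the four rescaled
functions satisfy the hypotheses of Lemma~\ref{compact} on
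$\Omega=\R^d\setminus\{x,y\}$. Let $(f,f_1,f_2,f_{12})$ be a subsequential
limit. By \eqref{eqs2},
\[
\Delta f=\rho^2f^2,\qquad\tfrac12\Delta f_i=\rho^2ff_i,\qquad
\tfrac12\Delta f_{12}=\rho^2(ff_{12}-f_1f_2)\qquad\text{on }\Omega,
\]
and these functions are smooth by elliptic regularity. Write $a_1=|z-x|$ and
$a_2=|z-y|$. Lemma~\ref{ulem}, Proposition~\ref{onepoint}, \eqref{b3} and
\eqref{b1} give
\begin{gather*}
A(a_1^{-2}\vee a_2^{-2})\le f\le A(a_1^{-2}+a_2^{-2}),\qquad
0\le f_{12}\le C(a_1^{2-p}+a_2^{2-p}),\\
|f_1-\kappa a_1^{-p}|\le Ca_1^{2-p},\qquad|f_2-\kappa'a_2^{-p}|\le Ca_2^{2-p}.
\end{gather*}
Fix once and for all a subsequential limit $(f^*,f_1^*,f_2^*,f_{12}^*)$ arising
from two mesoscopic probes.

For $\eta>0$, the function $f-(1+\eta)f^*$ tends to $-\infty$ at $x$ and $y$,
and to $0$ at infinity. Its Laplacian is positive wherever the function is
positive, so it has no positive maximum. Thus $f\le f^*$, and $f=f^*$ by
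symmetry.

Next, suppose that $\frac12\Delta h=\rho^2fh$ on $\Omega$ and
$|h|\le C(a_1^{2-p}+a_2^{2-p})$. By \eqref{symbol} and the lower bound on $f$,
the function $h_0=a_1^{-p}+a_2^{-p}$ satisfies $\frac12\Delta h_0\le\rho^2fh_0$.
The preceding argument applies to $\pm h-\eta h_0$ and shows that $h=0$. We use
this for $h=f_1-(\kappa/\kappa_*)f_1^*$, then for
$h=f_2-(\kappa'/\kappa_*)f_2^*$, and finally for
$h=f_{12}-(\kappa\kappa'/\kappa_*^2)f_{12}^*$. This identifies all subsequential
limits, and we evaluate them at $0$.
\end{proof}

We can now treat general functionals. In what follows, $F$ is either a boundary
functional, in which case $F_x=F(L(x+\cdot))$, or a microscopic probe.

\begin{proposition}\label{LLN}
The limit $\kappa(F)=\lim_{z\to\infty}|z|^p\,\bE_z[F_0]$ exists. It is positive
if $F\ge0$ and $\bE_z[F_0]>0$ for all but finitely many $z$. Set
\[
\bc(F)=\kappa(F)/\kappa_*,\qquad\Xi_x=F_x-\bc(F)\,Y_x^{(r_N)},
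\]
where $(r_N)$ is intermediate. If $a,\ve>0$ and $\varphi$ is smooth with compact
support in $\{|x|>2\ve\}$, then
\begin{equation}\label{LLNeq}
N^2\,\bP_0\Bigl(\sup_{|\zeta|\le\ve}\Bigl|N^{-\beta}\sum_x\varphi(\zeta+x/N)\,\Xi_x\Bigr|>a\Bigr)
\longrightarrow0 .
\end{equation}
\end{proposition}

\begin{proof}
Say that $F$ is \emph{simple} if it is a finite linear combination of translates
of microscopic probes. In that case $\kappa(F)$ exists by
Proposition~\ref{onepoint}. Let $H\subset\R^d\setminus\{0\}$ be compact. For
distinct $x,y\in H$, Proposition~\ref{twolimit} and bilinearity give
\[
N^{2p-2}\,\bE_0\bigl[\Xi_{\lfloor Nx\rfloor}\Xi_{\lfloor Ny\rfloor}\bigr]\longrightarrow
\bigl(\kappa(F)-\bc(F)\kappa_*\bigr)^2U_{12}=0 .
\]
By \eqref{b2}, the left side is at most $C|x-y|^{2-p}$ in absolute value, and
this is integrable on $H^2$. Since $2-2\beta=2p-2-2d$, we obtain, for every such
$H$,
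\begin{equation}\label{L2}
N^{2-2\beta}\sum_{x,y\in NH}\bigl|\bE_0[\Xi_x\Xi_y]\bigr|\longrightarrow0 .
\end{equation}
Let $J(\zeta)=N^{-\beta}\sum_x\varphi(\zeta+x/N)\Xi_x$. By Sobolev's inequality,
$\sup_{|\zeta|\le\ve}J(\zeta)^2$ is at most a constant times the integral, over
this ball, of the squares of the derivatives of $J$ of order at most two. By
\eqref{L2}, that integral has expectation $o(N^{-2})$. This proves
\eqref{LLNeq} for simple $F$.

Now let $F$ satisfy \eqref{defF}, and set
$G(\omega)=\sum_{b,b'\in K}\omega(b)e^{-c\omega(b')}$. The ratio $F/G$ is
bounded (with $0/0=0$). After multiplication by the indicator of
$\{\sum_K\omega\le k\}$, it has finite support in $\Z_+^K$. By the
Stone--Weierstrass theorem, it is then a uniform limit of linear combinations of
the functions $\exp(-\sum_Kg\omega)$ with $g>0$. Taking $k$ large, we find for
every $\eta>0$ a simple functional $F^\eta$ such that
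\begin{equation}\label{approx}
|F-F^\eta|(\omega)\le\eta\sum_{b,b',b''\in K}\omega(b)\,\omega(b'')\,e^{-c\omega(b')} .
\end{equation}
Each summand is a product of two translated microscopic probes. Hence
\eqref{b2} gives $\bE_z|F_0-F^\eta_0|\le C\eta\br z^{-p}$, with $C$ independent
of $\eta$. It follows that $\kappa(F)$ exists and that
$|\kappa(F)-\kappa(F^\eta)|\le C\eta$. Replacing $F$ by $F^\eta$ changes the
supremum in \eqref{LLNeq} by a variable whose expectation is at most
$C\eta N^{d-p-\beta}=C\eta N^{-2}$. This proves \eqref{LLNeq} in general.

Finally let $F\ge0$ and $f(z)=\bE_z[F_0]$. Restricting to the event that exactly
one child of the root has descendants in $K$, we get $f\ge mPf$ outside $K$,
where $m$ corresponds to $g=\infty\cdot\one_K$. If $F$ is a probe, we use
$w=mPw$ instead. The positivity criterion follows from Lemma~\ref{linear}(iii)
with $R$ large.
\end{proof}

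\section{Asymptotics for the boundary of the range}\label{sec4}

In this section all functionals are evaluated on $(\T_n,Z_n)$ unless stated
otherwise, and $N=n^{1/4}$. For $F$ as in Proposition~\ref{LLN}, set
\[
\nu_n^F=N^{-\beta}\sum_{x\in\Z^d}F_x\,\delta_{x/N},\qquad
B(h)=\sup_{z\in\R^d}\sum_{|x-z|\le h}|F_x|,\qquad B=\sum_x|F_x| .
\]

\begin{lemma}\label{tight}
The variables $N^{-\beta}B$ are uniformly integrable. For every $a>0$,
\[
\lim_{\ve\to0}\ \limsup_{n\to\infty}\ \PP\bigl(B(\ve N)>aN^\beta\bigr)=0 .
\]
\end{lemma}

\begin{proof}
By \eqref{defF}, it suffices to treat a microscopic probe $F=Y$ with
$\Lambda=L$. Let $|x|\le|y|$. Using \eqref{b1} if $|x-y|\ge|y|/2$ and \eqref{b2}
otherwise, we get
\[
\bE_0[Y_xY_y]\le C\br y^{-p}\bigl(\br x^{2-p}+\br{x-y}^{2-p}\bigr).
\]
Let $1\le h\le R$, and sum over $|x|\le|y|\le R$ with $|x-y|\le2h$. For a given
$y$ there are at most $C(h\wedge\br y)^d$ values of $x$. Since $2\beta-2>1/4$,
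\[
\bE_0\bigl[B(h)^2;\diam\le R\bigr]\le C\sum_{|y|\le R}\br y^{-p}(h\wedge\br y)^\beta
\le CR^{2\beta-2}(h/R)^{1/4}.
\]
Removing vertices can only increase $X_x$. So the value of $Y_x$ on $\T_n$ is at
most the sum of its values on the pieces, and the same is true of $B(h)$. The
Cauchy--Schwarz inequality and Lemma~\ref{cut}, with $\eta=1/4$, yield
\begin{equation}\label{second}
\EE\bigl[B(h)^2;\diam\cR_n\le R\bigr]\le CN^2R^{2\beta-2}(h/R)^{1/4}.
\end{equation}
Together with Lemma~\ref{diam}, this proves the second assertion.

On $\{\diam\cR_n\le R\}$ we have $B=B(R)$. Hence, for fixed $j$, the variables
$N^{-\beta}B\,\one_{\{\diam\cR_n\le2^jN\}}$ are bounded in $L^2$. Moreover, by
\eqref{second}, Lemma~\ref{diam} and the Cauchy--Schwarz inequality,
\[
\EE\bigl[N^{-\beta}B\,;\,2^jN<\diam\cR_n\le2^{j+1}N\bigr]\le C\,2^{j(\beta-1)}\,2^{-3j/2}.
\]
This is summable because $\beta<5/2$, and uniform integrability follows.
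\end{proof}

\begin{theorem}\label{main}
Let $F$ be a boundary functional or a microscopic probe, and let $\varphi$ be
bounded and continuous on $\R^d$. On the probability space where \eqref{snake}
holds,
\[
\nu_n^F(\varphi)\xrightarrow[n\to\infty]{L^1}\bc(F)\,\cL(\varphi),
\]
where $\cL$ is given by Proposition~\ref{hong} and $\bc(F)$ by
Proposition~\ref{LLN}. In particular, convergence in distribution holds jointly
for any finite family of pairs $(F,\varphi)$, and jointly with the convergence
of the rescaled walk to $V$.
\end{theorem}

\begin{proof}
By Lemma~\ref{tight}, it suffices to prove convergence in probability. By
Lemmas~\ref{diam} and~\ref{tight}, and since $\cL(\{0\})=0$, we may assume that
$\varphi$ is smooth with compact support in $\R^d\setminus\{0\}$.

Write $\nu_n^{(r)}$ for the measure associated with $Y^{(r)}$, and
$\ell_n^x=N^{d-4}L_n(\lfloor Nx\rfloor)$. Since $\beta+q=4$, we have for fixed
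$t>0$
\[
\nu_n^{(tN)}(\varphi)=\int\varphi\bigl(\lfloor Nx\rfloor/N\bigr)\,t^{-q}\,\ell_n^x\exp(-t^{d-4}\ell_n^x)\,dx .
\]
By \eqref{LT} and bounded convergence, this tends to $\cL^t(\varphi)$ in $L^1$.
Letting $t$ tend to $0$ slowly enough and using Proposition~\ref{hong}, we
obtain an intermediate sequence $(r_N)$ such that
$\nu_n^{(r_N)}(\varphi)\to\cL(\varphi)$ in probability. It remains to show that
\begin{equation}\label{goal}
N^{-\beta}\sum_x\varphi(x/N)\,\Xi_x\longrightarrow0\quad\text{in probability.}
\end{equation}

Let $\ve>0$ be so small that $\varphi$ is supported in $\{|x|>2\ve\}$. Cut
$\T_n$ as in Lemma~\ref{cut}. Let $E_n$ be the event that some piece $\T^i$,
$i\ge1$, has its root within distance $\ve N$ of the origin and contains all the
vertices that lie further away. We claim that $\PP(E_n)\ge1-\ve$ for large $n$,
if $\eta$ is small enough.

Since $V_0=V_1=0$, \eqref{snake} provides $s\in(0,1/4)$ such that, with
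probability at least $1-\ve/2$ for large $n$, $|Z_n(v_j)|\le\ve N$ whenever
$j\le sn$ or $j\ge(1-s)n$. Let $v$ be the most recent common ancestor of the
vertices $v_j$ with $\lfloor sn\rfloor\le j\le(1-s)n$. Its index is at most
$sn$, it has more than $n/2$ descendants, and its height is at least the minimal
height of these vertices minus one. The rescaled height function of $\T_n$
converges in distribution to a Brownian excursion \cite[Theorem~1.15]{LG05},
which vanishes at $0$ and is positive on $[s,1-s]$. So for small $\eta$, with
probability at least $1-\ve/2$ for large $n$, the vertex $v$ is higher than all
the $v_j$ with $j\le2\eta n$. In that case its index exceeds $2\eta n$, and it
has fewer than $\tau$ descendants. As $v$ and $v_*$ both have more than $n/2$
descendants, $v$ is a strict descendant of $v_*$. The piece containing $v$ then
contains all descendants of $v$, and its root has index at most $sn$. This
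proves the claim.

On $E_n$ and for large $n$, the sum in \eqref{goal} is unchanged if $\T_n$ is
replaced by that piece. Let $G$ be the indicator of the event in \eqref{LLNeq},
evaluated after moving the root of the spatial tree to $0$. Lemma~\ref{cut}
gives
\[
\PP\Bigl(\Bigl|N^{-\beta}\sum_x\varphi(x/N)\,\Xi_x\Bigr|>a\Bigr)\le\ve+C\eta^{-1}N^2\,\bE_0[G].
\]
The last term tends to $0$ by Proposition~\ref{LLN}. Since $\ve$ is arbitrarily
small, \eqref{goal} follows.
\end{proof}

\begin{corollary}\label{cor}
For each of the quantities $Q_n$ listed in the Introduction, there is a constant
$c_Q\in(0,\infty)$ such that $n^{-\beta/4}Q_n\to c_Q\,\cL(\R^d)$ in $L^1$ on the
probability space of \eqref{snake}. For every finite nonempty $K\subset\Z^d$, we
have in the same sense
\[
n^{-\beta/4}\bigl(\#(\cR_n-K)-\#\cR_n\bigr)\longrightarrow
\frac{\mathrm b(K)-\mathrm b(\{0\})}{\kappa_*}\,\cL(\R^d),
\]
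where $\cR_n-K=\{x-y:x\in\cR_n,\ y\in K\}$.
\end{corollary}

\begin{proof}
The last assertion follows from Theorems~\ref{hitting} and~\ref{main}, with
$F=\one_{\{\max_K\omega>0\}}-\one_{\{\omega(0)>0\}}$. Theorem~\ref{main} also
applies directly to the number of boundary sites, to the number of sites visited
exactly $k$ times, and to the number $Q_n^e$ of nearest-neighbor edges leaving
$\cR_n$.

For holes, let $F^k(\omega)=1/j$ if $0$ belongs to a component of $\{\omega=0\}$
of size $j\le k$, and $F^k(\omega)=0$ otherwise. This is a boundary functional,
and $\sum_xF^k_x$ counts the holes of size at most $k$. By the isoperimetric
inequality, there are at most $Ck^{-1/2}Q_n^e$ larger holes. Convergence
follows, with the finite constant $\lim_k\uparrow\bc(F^k)$.

For positivity we use the criterion of Proposition~\ref{LLN}. Any finite path
with steps in the support of $\theta$ is, with positive probability, followed by
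a line of descent, all other vertices being leaves attached to that line. These
leaves may be placed with their siblings, so that the range is exactly the path.
They may also be placed away from the origin. Let $z$ be a distant site. By
irreducibility, some path from $z$ visits the origin exactly $k$ times, which
settles the count of sites visited $k$ times. A path stopped when it first
reaches an endpoint of a given edge settles $Q_n^e$, and there are at least
$Q_n^e/(2d)$ boundary sites. Finally, every nearest-neighbor step can be
realized by a path of bounded diameter. So some path from $z$ covers the
boundary of a fixed large box while avoiding its center, and $\bc(F^k)>0$ for
large $k$.
\end{proof}

We now condition the walk to avoid a set. Let
$\cI_n=n^{-1}\sum_v\delta_{Z_n(v)/N}$. Compact sets are equipped with the
Hausdorff distance, and probability measures with the Prokhorov distance.

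\begin{theorem}\label{avoid}
Assume that $\theta$ is symmetric. Let $K$ be a finite nonempty subset of
$\Z^d\setminus\{0\}$, such that infinitely many sites can be reached from $0$ by
paths that avoid $K$ and have steps in the support of $\theta$. There is a
constant $c_K\in(0,\infty)$ such that
\[
\PP(\cR_n\cap K=\emptyset)\sim c_K\,n^{-q/4},\qquad n\to\infty .
\]
Moreover, for every bounded continuous function $G$,
\[
\EE\bigl[G(N^{-1}\cR_n,\cI_n)\bigm|\cR_n\cap K=\emptyset\bigr]\longrightarrow
\frac1{\EE[\cL(\R^d)]}\,\EE\int\cL(dx)\,G\bigl(\cS-x,\cI(x+\cdot)\bigr).
\]
\end{theorem}

\begin{proof}
We may assume that $G$ is Lipschitz. Choose $e\notin K$ with $\theta(e)>0$. Give
the root of $\T_n$ a parent $\bullet$, at an independent position with law
$\theta$. The probability of a given planted tree is proportional to
$\prod_v\mu(\deg v-1)$, the product being over all its vertices. Exchanging the
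roles of $\bullet$ and of a leaf is an involution on planted trees with a marked
leaf. It preserves this product, the number $\mathfrak l_n$ of leaves and, since
$\theta$ is symmetric, the law of the displacements. So the planted spatial
tree, viewed up to translation, is invariant in law under rerooting at a uniform
leaf of $\T_n$.

Let $v$ be a vertex of degree one of the planted tree, and let $y$ be the
position of its neighbor. Set $J(v)=0$ unless $v$ is at $y+e$ and the planted
tree avoids $y+K$. In that case, let $J(v)$ be the value of $G$ at the range and
the occupation measure of the other $n$ vertices, recentered at $y$ and
rescaled. Since $e\notin K$, the invariance gives
\begin{equation}\label{reroot}
\theta(e)\,\EE\bigl[G(N^{-1}\cR_n,\cI_n);\cR_n\cap K=\emptyset\bigr]=\EE[J(\bullet)]
=\EE\Bigl[\frac1{\mathfrak l_n}\sum_{v\text{ leaf of }\T_n}J(v)\Bigr].
\end{equation}

Let $Y$ be the microscopic probe that counts leaves with displacement $e$, with
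$g=\infty\cdot\one_{K-e}$. The leaves satisfying the two conditions above are
those counted by $\sum_xY_x$, except that the position of $\bullet$ excludes the
sites $x$ in a translate of $-K$. By Lemma~\ref{tight}, these sites contribute
$o(N^\beta)$ in probability. The largest displacement is $o(N)$ in probability.
So, by \eqref{snake}, for a remaining leaf at $x$, the difference between $J(v)$
and $G(\cS-x/N,\cI(x/N+\cdot))$ tends to $0$ in probability, uniformly in $v$.
By Theorem~\ref{main}, the nonnegative measures $\nu_n^Y$ converge weakly in
probability. Therefore
\[
N^{-\beta}\sum_vJ(v)\longrightarrow\bc(Y)\int\cL(dx)\,G\bigl(\cS-x,\cI(x+\cdot)\bigr)
\]
in probability, and also in $L^1$ by Lemma~\ref{tight}.

The offspring numbers in $\T_n$ are $n$ independent variables conditioned on an
event of probability $\pi(n)\ge cn^{-3/2}$. Hence
$\PP(|\mathfrak l_n/n-\mu(0)|>\ve)$ decays exponentially for each $\ve>0$. The
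last integrand in \eqref{reroot} is bounded by $\|G\|_\infty$, and we conclude
that
\[
n^{1-\beta/4}\,\EE\bigl[G(N^{-1}\cR_n,\cI_n);\cR_n\cap K=\emptyset\bigr]\longrightarrow
\frac{\bc(Y)}{\mu(0)\theta(e)}\,\EE\int\cL(dx)\,G\bigl(\cS-x,\cI(x+\cdot)\bigr).
\]
Since $d\ge2$, any two sufficiently distant sites are joined by a path avoiding
$K$. By our hypothesis and symmetry, each of them is joined to $0$ by such a
path, which we extend by the step $e$. As in the proof of Corollary~\ref{cor},
this gives $\bc(Y)>0$. Both assertions follow, because $1-\beta/4=q/4$.
\end{proof}

\section{Branching random walk}\label{sec5}

Consider now $j$ independent spatial trees with law $\bP_0$, that is, a
branching random walk started with $j$ particles at the origin. Let $L^{[j]}$ be
the sum of their local times. In this section, $\ell$ denotes the sum of the
local times of the atoms of a Poisson measure with intensity $(2/\rho)\N_0$. Up
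to a linear change of variables, this is the total local time of a
super-Brownian motion started from a point mass. We define $\cL^t$ by
\eqref{Lt}, and $\cL$ is the limit given by Hong's theorem.

\begin{theorem}\label{BRW}
For every boundary functional $F$ and every bounded continuous $\varphi$,
\[
j^{-\beta/2}\sum_{x\in\Z^d}\varphi(x/\sqrt j)\,F\bigl(L^{[j]}(x+\cdot)\bigr)
\xrightarrow[j\to\infty]{\rm(d)}\bc(F)\,\cL(\varphi),
\]
with the same constant $\bc(F)$ as in Theorem~\ref{main}.
\end{theorem}

\begin{proof}
Set $N=\sqrt j$, and evaluate all functionals on $L^{[j]}$. For a microscopic
probe and $j\ge2$, Lemma~\ref{ulem} and Proposition~\ref{onepoint} give
\[
\EE[Y_x]=j\,w(-x)\bigl(1-u(-x)\bigr)^{j-1}\le CN^2\br x^{-p}e^{-cN^2/\br x^2}\le CN^{2-p}.
\]
So the sites with $|x|\le\ve N$ contribute $O(\ve^d)$ in $L^1$. By \eqref{arm},
the diameter of the range divided by $N$ is tight. We may thus assume that
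$\varphi$ has compact support in $\R^d\setminus\{0\}$.

For two probes, with the functions of Section~\ref{sec3} evaluated at $0$,
\[
\EE[Y_xY'_y]=j\,w_{12}(1-\bar u)^{j-1}+j(j-1)\,w_1w_2(1-\bar u)^{j-2}.
\]
Multiplied by $N^{2p-4}$, this converges to
$\kappa\kappa'e^{-U}(U_{12}+U_1U_2)$ in the setting of
Proposition~\ref{twolimit}. It is also bounded by $C(\br{x-y}/N)^{2-p}$ when
$x/N$ and $y/N$ stay in a compact subset of $\R^d\setminus\{0\}$. The argument
leading to \eqref{L2} shows that $N^{-\beta}\sum_x\varphi(x/N)\Xi_x\to0$ in
$L^2$, for every simple $F$ and every intermediate sequence. The same bound,
applied to the terms of \eqref{approx}, gives convergence in $L^1$ for every
boundary functional.

Finally, Lemma~\ref{scaling} with $G(s)=1-\exp(-\sum_i\lambda_is_i)$ shows that
the finite-dimensional marginals of $(N^{d-4}L^{[j]}(\lfloor Nx\rfloor))_{x\ne0}$
converge to those of $\ell$. For fixed $t>0$, the variables
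$N^{-\beta}\sum_x\varphi(x/N)Y_x^{(tN)}$ are uniformly bounded, and their
moments therefore converge to those of $\cL^t(\varphi)$. We complete the proof
by letting $t$ tend to $0$ slowly enough.
\end{proof}

\section{Open problems and questions}\label{sec6}

\subsection{The outer boundary}

Adjacency to the infinite component of $\Z^d\setminus\cR_n$ is not a local
property, and Theorem~\ref{main} gives only an upper bound for the number of
sites having this property. We expect that this number grows with an exponent
strictly smaller than $\beta/4$. We have no candidate for its value.

\subsection{Large holes}

The proof of Corollary~\ref{cor} shows that the proportion of holes of size
greater than $k$ converges in probability to a constant. Scaling suggests that
this constant is equivalent to a multiple of $k^{-\beta/d}$ as $k\to\infty$. A
proof would require comparing large holes of $\cR_n$ with the components of
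$\R^d\setminus\cS$.

\subsection{Weaker assumptions}

The sixth moment of $\theta$ serves to make the effect of a single long jump
negligible in \eqref{taylor} and in Lemma~\ref{compact}. Does
Theorem~\ref{main} hold under the condition $\theta(|x|>r)=o(r^{-4})$ of
\cite{LGL}? If $\mu$ is only assumed to have finite variance, the power-law
error in \eqref{H} is no longer available, and it seems possible that slowly
varying corrections then appear in \eqref{intro}.

\end{document}
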